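# The Goldman–Margulis conjecture over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finitely generated purely hyperbolic group of isometries of Minkowski 3-space with algebraic coefficients acts properly if and only if its Margulis invariants are all positive or all negative. There is no restriction on the rank. Goldman and Margulis conjectured this for arbitrary real coefficients, where it is false. We deduce that properness is decidable for these groups, and prove an analogous theorem for pairs of hyperbolic metrics. The proof combines an auxiliary polynomial on the character variety with a study of pseudo-Anosov orbits in shear coordinates.

## 1. Introduction

Let $\gamma:p\mapsto gp+u$ be an isometry of $\mathbb R^{2,1}$ whose linear part $g\in \mathrm{SO}(2,1)^0$ is hyperbolic. Its *Margulis invariant* is
$$\alpha(\gamma)=\langle u,x^0(g)\rangle ,$$
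where $x^0(g)$ is the canonically oriented unit spacelike vector fixed by $g$. A group is *purely hyperbolic* if all its nontrivial elements are of this kind. Margulis [Mar] showed that if such a group acts properly, then $\alpha$ is positive on all nontrivial elements or negative on all of them. Goldman and Margulis [GM, §3] conjectured the converse.

The conjecture holds when the linear part uniformizes a three-holed sphere, by work of Jones and of Charette, Drumm and Goldman [CDG1]. The two-holed projective plane is treated in [CDG2]. For a Schottky linear part, with translation length function $\ell$, Goldman, Labourie and Margulis [GLM] proved that properness is equivalent, up to a global sign, to the stronger condition
$$\inf_{\gamma\ne1}\alpha(\gamma)/\ell(\gamma)>0. \tag{1}$$
Goldman, Labourie, Margulis and Minsky constructed groups with positive invariants that violate (1); see the introductions of [GLM, DGK2]. The conjecture is therefore false over $\mathbb R$. Their construction is infinite, and leaves open whether a counterexample can have integer, rational or algebraic coefficients. We show that it cannot.

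**Theorem 1.** *Let $\Gamma\subset \mathrm{SO}(2,1)^0\ltimes\mathbb R^{2,1}$ be a finitely generated purely hyperbolic group with algebraic coefficients. Then $\Gamma$ acts properly on $\mathbb R^{2,1}$ if and only if $\alpha>0$ on $\Gamma\setminus\{1\}$ or $\alpha<0$ on $\Gamma\setminus\{1\}$.*

**Corollary 2.** *There is an algorithm which, given generators of a group as in Theorem 1, decides whether it acts properly.*

The Margulis invariant is the derivative of geodesic length under a deformation of a hyperbolic surface [GM]. Our proof also applies to finite deformations.

**Theorem 3.** *Let $j,j'$ be the holonomies of two hyperbolic metrics with geodesic boundary on the same compact oriented surface with nonempty boundary. Suppose that both have algebraic traces. If $\ell_{j'}(\gamma)>\ell_j(\gamma)$ for all $\gamma\neq1$, then $\inf_{\gamma\ne1}\ell_{j'}(\gamma)/\ell_j(\gamma)>1$.*

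We add four remarks.

1. For a fixed Schottky linear part, the translation parts satisfying (1) form an open convex cone. This cone can require infinitely many inequalities [Ch]. Theorem 1 says that, for an algebraic linear part, every algebraic point of its boundary lies on a hyperplane $\alpha(\gamma)=0$.

2. The conclusion of Theorem 3 implies that $(j,j')$ acts properly on anti-de Sitter 3-space [GK]. We do not treat pairs in which one representation is not Fuchsian, or groups with parabolic elements.

3. A counterexample would make $\alpha$ exponentially small on curves that follow an irrational lamination. In Lemma 6 we compare this with Liouville's inequality. Such a comparison is used for the length norm of the modular torus by Risager [Ri, Lemmas 5 and 6]. Here the two bounds have the same order, and we sharpen the comparison with an auxiliary polynomial, as in Mahler's method [Mah, BB].

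4. Mahler's method normally starts from a functional equation, and none is given here. We show in Section 5 that a counterexample lies on an algebraic variety invariant under a pseudo-Anosov class. Sections 6 and 7 rule this out, using the convexity of length in shear coordinates [BBFS, Thé].

## 2. Deformations and null geodesics

Let $\Sigma$ be a compact connected oriented surface with nonempty boundary and negative Euler characteristic, and let $\Gamma=\pi_1\Sigma$. Let $\mathcal T$ be the space of conjugacy classes of lifts to $\mathrm{SL}_2(\mathbb R)$ of holonomies of hyperbolic metrics with geodesic boundary. For laminations, train tracks and mapping classes we refer to [FLP, PH].

To treat both theorems at once, fix $\kappa\in\{0,1\}$ and put $R=\mathbb R[\varepsilon]/(\varepsilon^2-\kappa\varepsilon)$. A *deformation* is a homomorphism $J:\Gamma\to \mathrm{SL}_2(R)$ whose specializations $j$ at $\varepsilon=0$ and $j'$ at $\varepsilon=\kappa$ lie in the same component of $\mathcal T$. Let $\mathcal D$ be the space of deformations up to conjugacy.

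- If $\kappa=0$, then $J$ is a tangent vector at $j$. We let $\alpha_J(\gamma)$ be the derivative of $\ell(\gamma)$ along it.
- If $\kappa=1$, then $J$ is the pair $(j,j')$. We put $\alpha_J=\ell_{j'}-\ell_j$.

In both cases $\alpha_J$ extends continuously and homogeneously to measured laminations. The length of a measured lamination is real analytic on $\mathcal T$ [Ke].

Call $J$ *exceptional* if it has algebraic entries, $\alpha_J>0$ on $\Gamma\setminus\{1\}$, and $\inf\alpha_J/\ell_j=0$. Our aim is to show that no deformation is exceptional.

### 2.1. The boundary map

Let $R^+$ be the group of units $t(1+\varepsilon a)$ with $t\in\mathbb R^\times$, $a\in\mathbb R$ and $1+\kappa a>0$. Define
$$\delta(t(1+\varepsilon a))=\begin{cases}a&\text{if }\kappa=0,\\ \log(1+a)&\text{if }\kappa=1.\end{cases}$$
This is a homomorphism $R^+\to\mathbb R$ with kernel $\mathbb R^\times$. If $P,Q\in R^+$ have factors $t$ of the same sign, then $\delta(P+Q)$ lies between $\delta P$ and $\delta Q$, strictly so unless these are equal.

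Write
$$T_\gamma=\operatorname{tr}J(\gamma)=t_\gamma(1+\varepsilon a_\gamma).$$
By the trace–length relation, $\delta T_\gamma$ and $\alpha_J(\gamma)$ have the same sign and comparable size.

Cut $\Sigma$ into a disc along disjoint geodesic arcs, and use the dual free basis of $\Gamma$. Write $|\gamma|$ for the cyclically reduced word length, which is comparable to $\ell_j(\gamma)$. The boundary $\partial\Gamma$ is the set of infinite reduced words $x=x_0x_1\cdots$, with shift $\sigma$. There are Hölder maps $\xi:\partial\Gamma\to R^2$ and $\omega:\partial\Gamma\to R^+$ such that
$$J(x_0)\,\xi(\sigma x)=\omega(x)\,\xi(x),\qquad \det(\xi(x),\xi(y))\in R^+\quad(x\ne y).$$
For $\kappa=1$, take unit vectors representing the limit maps of $j$ and $j'$, with signs matched along a path in $\mathcal T$. For $\kappa=0$, take the unit vector for $j$ together with its derivative. Limit maps of Schottky groups vary holomorphically with locally uniform Hölder bounds. Hence the Hölder constants of $\xi$ and $\omega$ can be taken locally uniform in $J$.

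For cyclically reduced $\gamma$, the expanding eigenvalue of $J(\gamma)$ is
$$\Lambda(\gamma)=\prod_{0\le i<|\gamma|}\omega(\sigma^i\gamma^\infty),\qquad\text{and}\qquad \alpha_J(\gamma)=2\,\delta\Lambda(\gamma). \tag{2}$$

### 2.2. The null lamination

From here to the end of Section 5 we assume that $J$ is exceptional. We choose it so that $3g-3+b$ is minimal, where $\Sigma$ has genus $g$ and $b$ boundary components.

All periodic sums of $\delta\omega$ are positive. By the Mañé–Conze–Guivarc'h lemma [Bou], $\delta\omega$ differs from a nonnegative function by a Hölder coboundary. After rescaling $\xi$ we may therefore assume $\delta\omega\ge0$.

Call a geodesic *null* if $\delta\omega$ vanishes on every ray of its cutting sequence, in both directions. Suppose that $\alpha_J(\gamma_i)/|\gamma_i|\to0$. By (2), applied to $\gamma_i^{\pm1}$, every limit of the normalized length measures on the $\gamma_i$ is supported on null geodesics. Thus the null geodesics form a nonempty closed set. None of them is closed.

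The next lemma is a version of the fact that maximally stretched geodesics do not cross [Thu, GK, DGK1].

**Lemma 4.** *A recurrent null geodesic crosses no null geodesic.*

*Proof.* For $h\in\Gamma$ put $\xi_h(x)=J(h)\xi(h^{-1}x)$. Moving $h$ one step towards $x$ in the Cayley tree multiplies $\xi_h(x)$ by $\omega(h^{-1}x)$. If $x$ is an endpoint of a null geodesic, then $\xi_h(x)$ is eventually constant modulo $\mathbb R^\times$ as $h\to x$. Call this vector $\hat x$. It depends equivariantly on $x$. Put $D(x,y)=\delta\det(\hat x,\hat y)$.

Let $(x,x')$ be null, and let $y\ne x$ be an endpoint of a null geodesic. For a vertex $h$ of $(x,x')$ we have
$$D(x,x')=\delta\det(\xi(h^{-1}x),\xi(h^{-1}x')),\qquad D(x,y)\ge\delta\det(\xi(h^{-1}x),\xi(h^{-1}y)),$$
where the inequality uses $\delta\omega\ge0$. As $h\to x$, the words $h^{-1}x'$ and $h^{-1}y$ share longer and longer prefixes, while $h^{-1}x$ begins with a different letter. Hence $D(x,y)\ge D(x,x')$.

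Now let $(x,x')$ and $(y,y')$ be crossing null geodesics. Writing brackets for determinants, Ptolemy's relation is
$$[\hat x,\hat x'][\hat y,\hat y']=[\hat x,\hat y][\hat x',\hat y']+[\hat x,\hat y'][\hat y,\hat x'].$$
The two terms on the right have the same sign. Each of the four brackets there has $\delta$ at least $\max(D(x,x'),D(y,y'))$. It follows that all six brackets have the same value of $\delta$. By Cramer's rule,
$$\mathbb R\hat x+\mathbb R\hat x'=\mathbb R\hat y+\mathbb R\hat y'.$$
If $(x,x')$ is recurrent, then $(\gamma x,\gamma x')$ also crosses $(y,y')$ for some $\gamma\neq1$. So $J(\gamma)$ preserves this real plane and has real trace. This gives $\alpha_J(\gamma)=0$, a contradiction. ∎

**Lemma 5.** *There is a minimal lamination $\mathcal L$ with null leaves that fills $\Sigma$. Every nonzero measured lamination with null leaves has support $\mathcal L$.*

*Proof.* By Lemma 4, a minimal closed set of null geodesics is a minimal lamination $\mathcal L$. Close up long leaf segments that return to a cutting arc nearby and in the same direction. The resulting curves lie in a small neighbourhood of $\mathcal L$, and have $\alpha_J=O(1)$ by Hölder continuity. Hence the restriction of $J$ to the subsurface filled by $\mathcal L$ is exceptional. By minimality, that subsurface is $\Sigma$.

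A measured lamination with null leaves neither crosses $\mathcal L$ nor contains a closed leaf. Its support is therefore $\mathcal L$. ∎

## 3. Train tracks and trace coordinates

Let $G_n$ be the Rauzy graph of $\mathcal L$. Its vertices are the words of length $2n$ read along leaves, in either direction. Its directed edges are the words of length $2n+1$, each labelled by its middle letter. A *circuit* is a nonconstant directed closed path. It spells a cyclically reduced word.

Leaf segments with the same word form a band in $\Sigma$. Collapsing the bands gives a train track $\tau_n$, whose orientation double cover is $G_n$. For large $n$, the complement of the bands consists of the complementary regions of $\mathcal L$ with their finitely many spikes truncated. Passing from $n$ to $n+1$ moves each truncation one step deeper.

We call a maximal path through bivalent vertices a *branch*. For large $n$ the description above gives the following facts.

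- The graph $G_n$ has $O(n)$ edges and $O(1)$ branches. Its components are strongly connected, so its embedded circuits span $H_1(G_n;\mathbb Q)$.
- For $n'\ge n$, the natural map $G_{n'}\to G_n$ is a homotopy equivalence.
- The complementary regions of $\tau_n$ are discs and peripheral annuli. Thus $\pi_1\tau_n\to\Gamma$ is onto, and the $\tau_n$ lie in finitely many mapping class group orbits.

Below, $\theta<1$ is a constant that we may increase finitely many times. Heights are absolute logarithmic Weil heights.

**Lemma 6.** *For large $n$, every circuit $w$ in $G_n$ satisfies $0<\alpha_J(w)\ll|w|\theta^n$ and $|w|\gg n$.*

*Proof.* Each ray of $w^\infty$ shares its first $n$ letters with a ray of $\mathcal L$. The first claim follows from (2).

The number $a_w$ is nonzero, lies in a fixed number field, and has height $O(|w|)$. Liouville's inequality gives $a_w\ge e^{-C|w|}$. If $|w|\le n$, then also $a_w\ll n\theta^n$. The second claim follows. ∎

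Choose one model track $\tau$ in each of the finitely many orbits. Let $G$ be its orientation cover, with bivalent vertices erased. Attach an arbitrary $2\times2$ matrix to each branch of $G$. By Le Bruyn and Procesi [LP, Thm. 1], the trace along any circuit is a polynomial with rational coefficients in the traces along a fixed finite set $\mathcal C$ of circuits. We enlarge $\mathcal C$ so that it contains all embedded circuits, and a circuit $c_0$ representing a simple closed curve carried by $\tau$.

Choose a basis of the lattice of relations $\sum_{c\in\mathcal C} n_c[c]=0$ in $H_1(G;\mathbb Z)$. Write the corresponding monomials $\prod T_c^{n_c}$ as
$$r_i=1+p_i+\varepsilon q_i .$$
The *trace coordinates* of a deformation relative to $\tau$ are
$$Z=\big((1/t_c)_{c\in\mathcal C},\ (a_c)_{c\in\mathcal C},\ (p_i)_i,\ (q_i)_i\big).$$

**Lemma 7.** *Let $w$ be a circuit in $G$, and write $[w]=\sum n_c[c]$ with integers $n_c\ge0$. There is a Laurent polynomial $P_w$ over $\mathbb Q$ such that*
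$$T_w=P_w(r)\prod_c T_c^{n_c},\qquad P_w(1,\dots,1)=1. \tag{3}$$

*Proof.* The polynomial expressing $T_w$ can be taken homogeneous in each branch matrix. Each of its monomials then has homology class $[w]$, so it is $\prod T_c^{n_c}$ times a Laurent monomial in the $r_i$. To find $P_w(1,\dots,1)$, set every branch matrix equal to $\operatorname{diag}(1,0)$. ∎

A *directed map* of graphs sends vertices to vertices, branches to directed paths (possibly constant), and circuits to circuits.

**Lemma 8.** *Let $n$ be large, let $\iota:G\to G_n$ be a directed map, and let $J'$ lie in a sufficiently small fixed neighbourhood of $J$. Substitute $\operatorname{tr}J'(\iota c)$ for $T_c$. Then $1/t_c$, $p_i$ and $q_i$ are $O(\theta^n)$, uniformly in $\iota$ and $J'$.*

*Proof.* All infinite directed paths from a given vertex of $G_n$ have the same first $n$ labels. For circuits $w,w'$ based at that vertex, (2) and Hölder continuity give
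$$\Lambda(ww')=\Lambda(w)\Lambda(w')(1+O(\theta^n)).$$
Indeed, the factors at distance $k$ before a junction differ by $O(\theta^{n+k})$.

Two families of circuits in $G$ with the same total homology class traverse each branch equally often. They are therefore related by finitely many moves $\{w,w'\}\leftrightarrow\{ww'\}$. Fix these moves for the relation defining $r_i$, and apply $\iota$ to them. Finally, Lemma 6 shows that every circuit in $G_n$ has $\Lambda^{-1}=O(\theta^n)$, and its trace is $\Lambda+\Lambda^{-1}$. ∎

## 4. An auxiliary polynomial

A sequence in an irreducible variety over $\overline{\mathbb Q}$ is *generic* if every proper subvariety contains only finitely many of its terms.

**Lemma 9.** *Let $Y$ be a normal, geometrically irreducible affine variety of dimension $d\ge1$ over a number field $K\subset\mathbb C$. Let $Z:Y\to\mathbb A^N$ be a finite morphism over $K$. Let $o\in Y(K)$ satisfy $Z(o)=0$, and let $(\mathcal O,\mathfrak m)$ be its local ring.*

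*Let $(y_n)$, indexed by an infinite set of positive integers, be a generic sequence converging to $o$. Assume that $Z(y_n)\in K^N$ has height $O(n)$ and size $O(\theta^n)$. Then for each $k$ there is $B$ such that every $f\in\mathcal O$ with $f(y_n)=O(e^{-Bn})$ belongs to $\mathfrak m^k$.*

*Proof.* Fix an integer-valued divisorial valuation $\nu$ centred at $o$. Izumi's theorem [Iz, BFJ] states that $\operatorname{ord}_{\mathfrak m}\le\nu\le C\operatorname{ord}_{\mathfrak m}$ on $\mathcal O$. Put $\mathfrak a_T=\{\nu\ge T\}$ and $l(T)=\dim_K\mathcal O/\mathfrak a_T$. Then $l(T)\ll T^d$.

A power of $\mathfrak m$ lies in the ideal generated by the coordinates of $Z$. Hence there is $c>0$ such that, for large $T$, every element of $\mathfrak a_T$ is $O(e^{-cTn})$ at $y_n$.

Let $P$ be a polynomial in $Z$ over $K$, of degree at most $D$, which is nonzero on $Y$. Genericity and Liouville's inequality give
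$$|P(y_n)|\gg_P e^{-C_1Dn}$$
for large $n$, with $C_1$ independent of $P$ and $D$. Fix an integer $A>C_1/c$.

Suppose that $f\notin\mathfrak m^k$, so that $\nu(f)\le Ck$. Since $(\mathfrak a_T:f)=\mathfrak a_{T-\nu(f)}$,
$$\dim_K\mathcal O/(f\mathcal O+\mathfrak a_T)=l(T)-l(T-\nu(f)).$$
Summing over $AD\le T\le2AD$ shows that this dimension is $O(kD^{d-1})$ for at least one such $T$. The polynomials in $Z$ of degree at most $D$ span a space of functions on $Y$ of dimension at least $D^d/d!$. So for some $D$ depending on $k$ but not on $f$, a nonzero such function $P$ lies in $f\mathcal O+\mathfrak a_T$. Then
$$e^{-C_1Dn}\ll|P(y_n)|\ll|f(y_n)|+e^{-cADn}.$$
Thus $|f(y_n)|\gg e^{-C_1Dn}$, and we may take $B=C_1D+1$. ∎

## 5. An invariant subvariety

All traces on $\Gamma$ are polynomials over $\mathbb Q$ in finitely many of them. The coefficients of $1$ and $\varepsilon$ in these finitely many traces map $\mathcal D$ to an affine space. Let $\mathcal X$ be the Zariski closure of the image. We identify a deformation with its point in $\mathcal X$. Mapping classes act on $\mathcal X$ by polynomial automorphisms $J'\mapsto J'\circ\varphi$.

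**Proposition 10.** *There are a pseudo-Anosov class $\varphi$, with attracting and repelling measured laminations $\mu^+$ and $\mu^-$, and a subvariety $V=V\circ\varphi$ of $\mathcal X$ containing $J$, such that $\alpha_J(\mu^-)>0$ and*
$$\alpha_{J'}(\mu^+)=0\quad\text{for all }J'\in\mathcal D\cap V\text{ near }J. \tag{4}$$

*Proof. Step 1: choice of $V$ and $\varphi$.* For large $m$, choose a mapping class $h_m$ taking a model track $\tau^{(m)}$ to $\tau_{2^m}$, and put $J_m=J\circ h_m$. The circuits in $\mathcal C$ correspond to words of length $O(2^m)$. By Lemmas 6 and 8,
$$Z(J_m)\text{ has height }O(2^m)\text{ and size }O(\theta^{2^m}). \tag{5}$$

A branch of $G_{2^{m+k}}$ has length $O(2^{m+k})$, while every circuit of $G_{2^m}$ has length $\gg2^m$. The branch therefore runs over only $O(2^k)$ branches of $G_{2^m}$. Sliding the images of vertices forward gives a directed map between the model graphs. For fixed $k$ there are finitely many possibilities for this map. Since the tracks carry $\Gamma$, there are also finitely many possibilities for $h_m^{-1}h_{m+k}$.

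Take one copy of $\mathcal X$ for each model track. Let $W$ be the Zariski closure of the points $(\tau^{(m)},J_m)$ in their disjoint union. These points are algebraic, and there are infinitely many of them because $0\ne1/t_c\to0$. Let $V_0$ be a component of $W$ of maximal dimension $d\ge1$.

There are only countably many subvarieties over $\overline{\mathbb Q}$, so $(J_m)_{m\in S}$ is generic in $V_0$ for some infinite set $S$. By a diagonal argument we may assume that, for all $k<k'$, the models, the directed map and the mapping class relating levels $m+k$ and $m+k'$ are eventually constant for $m\in S$. Then $(J_{m+k})_{m\in S}$ is eventually a generic sequence in a translate $V_k$ of $V_0$. As $V_k\subset W$ has dimension $d$, it is a component of $W$.

The rational map $Z$ is generically finite on $V_k$. Indeed, by (3) it determines the traces of all circuits. The circuits at one vertex form a semigroup that generates a subgroup of index at most two in $\Gamma$. Hence $Z$ determines $T_\gamma^2=T_{\gamma^2}+2$ for every $\gamma$, and $T_\gamma$ is generically a unit.

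Let $Y_k$ be the normalization of the closure of $Z(V_k)$ in the function field of $V_k$. It is birational to $V_k$, and $Z$ is a finite morphism on it. For large $m\in S$ we may regard $J_{m+k}$ as a point of $Y_k$. By (5) and a second diagonal argument, we may assume that these points converge to a point $o_k$ of the finite fibre over $0$.

There are finitely many possible pairs $(V_k,o_k)$. Choose $k<k'$ giving the same pair, with $k'-k$ large, and replace $S$ by $S+k$. We obtain a model $\tau$ with cover $G$, varieties $V$ and $Y$, a point $o$, and a mapping class $\varphi$ with $V\circ\varphi=V$. Both $J_m$ and $J_m\circ\varphi$ converge to $o$ along $S$.

On circuits, $\varphi$ is induced by a directed map $\iota:G\to G$. As $k'-k$ is large, $\iota$ at least doubles the number of branches of every circuit. This follows by splitting the circuit into embedded ones and applying Lemma 6.

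*Step 2: an inequality near $o$.* Let $\mathcal O$ be the local ring of $Y$ at $o$, over a number field of definition for all the data. Let $\mathfrak q\subset\mathcal O$ be the ideal generated by the $q_i$. We claim that $a_c\in\mathfrak q$ for every $c\in\mathcal C$.

Fix $s$, and put $n=2^m$ for $m\in S$. For large $m$, the embedded circuits of $G_{2^sn}$ give a fixed finite set of circuits $w$ in $G$. They span $H_1(G;\mathbb Q)$. By Lemma 6,
$$a_w(J_m)\ll_s n\,\theta^{2^sn}.$$
Write $N[c]=\sum k_w[w]$ with integers $N>0$ and $k_w$. By (3),
$$(1+\varepsilon a_c)^N\equiv\prod_w(1+\varepsilon a_w)^{k_w}\pmod{\mathfrak q}.$$
The coefficient of $\varepsilon$ on the left is $a_c$ times a unit of $\mathcal O$. Hence $a_c\equiv f\pmod{\mathfrak q}$ for some $f$ in the ideal generated by the $a_w$.

Taking $s$ large, Lemma 9 places $f$ in any prescribed power of $\mathfrak m$. Krull's intersection theorem now proves the claim. In particular, on a neighbourhood of $o$ in $Y(\mathbb C)$,
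$$\max_c|a_c|\le C\max_i|q_i|. \tag{6}$$

*Step 3: forward orbits stay near $o$.* By (3), $Z(J'\circ\varphi)$ is a rational function of $Z(J')$ which is regular at $0$. Since $Y$ is normal and finite over $Z(Y)$, the birational map $\Phi$ of $Y$ induced by $\varphi$ is regular at $o$. By Step 1, $\Phi(o)=o$.

Choose a small compact neighbourhood $\mathcal U$ of $o$ on which these maps are regular and (6) holds, and which contains no other point over $0$. There is $\eta\in(0,\frac12)$ such that $y\in\mathcal U$ and $|Z(y)|<\eta$ imply $\Phi(y)\in\mathcal U$.

Fix a large $m\in S$. Let $J'\in\mathcal D\cap V$ be close to $J_m$, so that it defines a point $y\in\mathcal U$. Apply Lemma 8 to $\iota^e$, followed by the identification of $G$ with $G_{2^m}$. It shows that the coordinates $1/t_c,p_i,q_i$ of $J'\circ\varphi^e$ are $O(\theta^{2^m})$, uniformly in $e\ge0$.

As long as $\Phi^e(y)\in\mathcal U$, inequality (6) gives the same bound for the $a_c$. Then $|Z(\Phi^e y)|<\eta$, and so $\Phi^{e+1}(y)\in\mathcal U$. By induction this holds for all $e$. Consequently
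$$\alpha_{J'}(\varphi^ec_0)=O(1),\qquad\text{while}\qquad|\varphi^ec_0|\to\infty. \tag{7}$$

*Step 4: $\varphi$ is pseudo-Anosov.* Transport $V$, $\varphi$ and $c_0$ by $h_m$, so that $J$ takes the place of $J_m$. By (7) and Lemma 5, every projective limit of the simple curves $\varphi^ec_0$ has support $\mathcal L$.

If a power of $\varphi$ fixed an essential nonperipheral simple closed curve, its intersection numbers with $\varphi^ec_0$ would be bounded. That curve would then be disjoint from $\mathcal L$, which is impossible. So $\varphi$ is pseudo-Anosov, and $\mu^+$ has support $\mathcal L$. Now (7) gives (4).

Finally, suppose that $\alpha_J(\mu^-)=0$. The curves $\varphi^{-e}c_0$ then show that the leaves of $\mu^-$ are null, contrary to Lemma 5. ∎

## 6. Shear coordinates and orbit closures

This section uses no arithmetic assumption. Let $\psi$ be a pseudo-Anosov class with attracting measured lamination $\mu$ and stretch factor $\lambda>1$. Complete the support of $\mu$ to a maximal lamination by adding diagonals in its complementary polygons, and a leaf spiralling to $\partial\Sigma$ from each spike of each crown. Fix a component of $\mathcal T$. After passing to a power, $\psi$ preserves this component, each boundary curve and each added leaf.

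Let $\mathcal H$ be the finite-dimensional space of transverse cocycles for this lamination in the interior of $\Sigma$. The integer-valued cocycles form a lattice in $\mathcal H$.

We use the shear coordinates of Thurston and Bonahon [Thu, Bon]. They identify our component of $\mathcal T$ real analytically with the open convex cone
$$\{x\in\mathcal H: L(x)>0,\ b_i(x)>0\text{ for all }i\}.$$
Here the length $L$ of $\mu$ and the boundary lengths $b_i$ are linear forms, and the $b_i$ are integral. The version with boundary follows from the closed case by doubling. The map $j\mapsto j\circ\psi$ becomes a lattice automorphism $M$, with $L\circ M=\lambda L$ and $b_i\circ M=b_i$.

A *positive series* is a sum $E(x)=\sum_\beta N_\beta e^{\beta(x)}$, where the $N_\beta$ are nonnegative integers and the $2\beta$ are integral linear forms. Since the coefficients are integers,
$$E(tx)\le E(x)^t\qquad(t\ge1). \tag{8}$$

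**Lemma 11.**

1. *There is $f\in\mathcal H$ with $L(f)=1$ and all $b_i(f)=0$, such that $\lambda^{-n}M^nx\to L(x)f$ for every $x$.*
2. *Each $|t_\gamma|$ is a positive series converging on the whole half-space $L>0$.*
3. *The length of every measured lamination is a convex function on the cone.*

*Proof.* (1) The cocycles vanishing on the added leaves are the transverse cocycles for $\mu$, and $M$ acts trivially on the quotient by them. They form the anti-invariant first homology of the orientation cover of a neighbourhood of $\mu$ [Bon].

On this cover, $\psi$ lifts to a pseudo-Anosov map with orientable foliations. For such a map, the eigenvalue of largest modulus on homology is unique and simple, and has modulus $\lambda$ [Mc, §5]. Boundary classes contribute only roots of unity. The claim follows from $L\circ M=\lambda L$ and $b_i\circ M=b_i$.

(2) This is clear for peripheral $\gamma$. Otherwise let $P_0$ be an ideal triangle met by the axis of $\gamma$. Let $P$ run through the triangles crossed from $P_0$ up to, but not including, $\gamma P_0$.

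By the definition of shear, the horocyclic path through the distinguished points of $P_0$ crosses between the entry and exit sides of $P$ with length $e^{\beta_P(x)}$. Here $\beta_P(x)=\pm x(P_0,P)$, according as these sides meet on the left or on the right. Thus $\pm j(\gamma)$ is conjugate to the ordered product of the corresponding matrices
$$\begin{pmatrix}1&e^{\beta_P(x)}\\0&1\end{pmatrix}\quad\text{or}\quad\begin{pmatrix}1&0\\e^{\beta_P(x)}&1\end{pmatrix},$$
followed by the diagonal matrix with entries $e^{\pm x(P_0,\gamma P_0)/2}$. Expanding the trace gives a positive series, which converges wherever $\sum_Pe^{\beta_P(x)}$ does.

All but finitely many $P$ correspond to the successive crossings $P_1,P_2,\dots$ of $\gamma$ with one of the finitely many spikes that follow $\mu$. The width of a spike at depth $s$ is comparable to $e^{-s}$. Unique ergodicity of $\mu$ therefore gives
$$\beta_{P_k}(x)/k\to-L(x)/i(\gamma,\mu)$$
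for $x$ in the cone. Both sides are linear and the cone is open, so this holds locally uniformly on $\mathcal H$. Convergence for $L>0$ follows.

(3) The logarithm of a positive series is convex, and $\ell(\gamma)=\lim\frac2k\log|t_{\gamma^k}|$. Now pass to limits of weighted curves. This recovers the convexity proved in [Thé]. ∎

If $\kappa=0$, write a deformation as $(x,v)$, with base point $x\in\mathcal H$ and tangent vector $v\in\mathcal H$. If $\kappa=1$, let $x\in\mathcal H^2$ denote the pair of cocycles, and omit $v$. In both cases $\psi$ acts by $M$ on each factor. Put
$$g=\lim_{n\to\infty}\lambda^{-n}M^nx,$$
and let $U_g$ be the smallest rational subspace containing $g$.

**Proposition 12.** *The Zariski closure in $\mathcal X$ of the forward $\psi$-orbit of $(x,v)$ contains every deformation $(x+F,v)$ with $F\in U_g$.*

*Proof.* Put $(x_n,v_n)=(M^nx,M^nv)$. Consider finite sums $H=\sum P_\beta(v)e^{\beta(x)}$, with real polynomials $P_\beta$ and integral forms $2\beta$. Say that $H$ has *weight* $w$ if $\beta(g)=w$ for all its terms. Call it *negligible* if, in addition,
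$$H(x_n,v_n)=O(e^{(w-\eta)\lambda^n})\quad\text{for some }\eta>0.$$

We first show that negligible sums vanish on the orbit. Their common zero set $\mathcal N$ is invariant under $M^{\pm1}$ and under translation by $\mathbb Rg$. By Hilbert's basis theorem, it is defined by finitely many of them, say $H_1,\dots,H_s$. Put $y_n=x_n-\lambda^ng=o(\lambda^n)$. Then $H_i(y_n,v_n)=O(e^{-\eta\lambda^n})$.

The Hörmander–Łojasiewicz inequality [Hö] states that for a real polynomial $Q$ there are positive constants $A,B,C$ with
$$\min\big(1,\operatorname{dist}(z,Q^{-1}(0))\big)^A\le C(1+|z|)^B|Q(z)|.$$
Use as variables $v$ and the exponentials $X_k,X'_k$ of plus and minus one half of the lattice coordinates of $x$. Take $Q=\sum H_i^2+\sum(X_kX_k'-1)^2$.

At $(y_n,v_n)$, all these variables are at most $e^{o(\lambda^n)}$ in absolute value, and the $X_k$ are at least $e^{-o(\lambda^n)}$. The nearest zero of $Q$ therefore has $X_k>0$ for large $n$. Taking logarithms, we find that $(y_n,v_n)$ is within $O(e^{-\eta'\lambda^n})$ of $\mathcal N$, for some $\eta'>0$. Translating by $\lambda^ng$ and applying $M^{-n}$ gives
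$$\operatorname{dist}((x,v),\mathcal N)\ll\|M^{-1}\|^ne^{-\eta'\lambda^n}\to0.$$
So $(x,v)$ lies in $\mathcal N$, and so does its orbit.

Now take a real polynomial on $\mathcal X$ that vanishes on the orbit. By Lemma 11 it has an expansion $\sum P_\beta(v)e^{\beta(x)}$ with
$$|P_\beta(v)|\ll(1+|v|)^DN_\beta,$$
where $E=\sum N_\beta e^\beta$ is a positive series converging wherever $L>0$ on each factor. In particular $E$ converges near $g$. Only finitely many terms can thus have weight above a given bound. Group the terms by weight into finite sums $H_w$.

Suppose that some $H_w$ does not vanish identically on the orbit, and take the largest such $w$. On the orbit, $H_w$ is minus the sum of the terms of weight at most $w'$, for some $w'<w$. For fixed small $\eta>0$ write
$$x_n=(1-\eta)\lambda^ng+\eta\lambda^ng_n,\qquad g_n\to g.$$
By (8), for large $n$,
$$\sum_{\beta(g)\le w'}N_\beta e^{\beta(x_n)}\le e^{(1-\eta)w'\lambda^n}E(g_n)^{\eta\lambda^n}.$$
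If $\eta$ is small enough, this makes $H_w$ negligible, a contradiction.

So every $H_w$ vanishes at $(x,v)$. Two rational forms that agree at $g$ agree on $U_g$. Translation by $F\in U_g$ therefore multiplies each $H_w$ by a constant, and the polynomial vanishes at $(x+F,v)$. ∎

## 7. Uniform positivity and proper actions

**Theorem 13.** *No deformation is exceptional.*

*Proof.* Suppose otherwise, and take $J,\varphi,V$ from Proposition 10. Replace $\varphi$ by a power so that Section 6 applies to both $\varphi$ and $\varphi^{-1}$. Write $\ell^\pm$ for the length of $\mu^\pm$.

The function $\ell^++\ell^-$ is proper on each subset of $\mathcal T$ with prescribed boundary lengths. Indeed, a divergent sequence has a limit point in Thurston's boundary, and that lamination crosses $\mu^+$ or $\mu^-$.

In the coordinates attached to $\varphi^{-1}$ we have $L=\ell^-$. For any $y$ in the cone, $\ell^-(y+sf)\to0$ as $s\downarrow-L(y)$, while the boundary lengths stay fixed. Hence
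$$\ell^+(y+sf)\to\infty\qquad\text{as }s\downarrow-L(y). \tag{9}$$

*The case $\kappa=0$.* Write $J=(x,v)$ in the coordinates attached to $\varphi^{-1}$, and put $x_s=x+sf$. By Proposition 12, $(x_s,v)\in V$. By (4), $\partial_v\ell^+(x_s)=0$ for small $s$. By analyticity this holds for all $s>-L(x)$.

Let $x_*=x-L(x)f$. Since $L(v)=\alpha_J(\mu^-)>0$, the point $x_*+tv$ lies in the open cone for some small $t>0$. Convexity gives
$$\ell^+(x_s+tv)\ge\ell^+(x_s)+t\,\partial_v\ell^+(x_s)=\ell^+(x_s).$$
As $s\downarrow-L(x)$, the left side tends to the finite value $\ell^+(x_*+tv)$. This contradicts (9).

*The case $\kappa=1$.* Write $J=(x,x')$ in the coordinates attached to $\varphi$, so that $L=\ell^+$. By (4), $L(x)=L(x')$.

Let $U$ be the smallest rational subspace containing $f$. The $b_i$ vanish on $U$. Also $\dim U\ge2$, since $\lambda>1$ is an algebraic unit and hence irrational. By Proposition 12,
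$$J_F=(x+F,x'+F)\in V\qquad\text{for }F\in U\text{ with }L(x+F)>0.$$
On this convex set of $F$, consider the analytic function
$$\rho(F)=\ell^-(x'+F)/\ell^-(x+F).$$
We have $\rho(0)>1$, because $\alpha_J(\mu^-)>0$.

Suppose that $\rho$ is not constant. Then $\rho(F)\notin\mathbb Q(\lambda)$ for some arbitrarily small $F$. Write $J_F=(y,y')$ in the coordinates attached to $\varphi^{-1}$, and let $f^-$ be the vector of Lemma 11 for those coordinates. The limit $g$ is a multiple of $(f^-,\rho(F)f^-)$.

A multiple of $f^-$ has coordinates in $\mathbb Q(\lambda)$. So every rational form vanishing at $g$ also vanishes at $(f^-,0)$. Proposition 12 gives $(y+sf^-,y')\in V$. By (4), $\ell^+(y+sf^-)=\ell^+(y')$ for small $s$, and hence for all admissible $s$. This contradicts (9).

Thus $\rho$ is a constant greater than $1$. Return to the coordinates attached to $\varphi$, and let $F\in U$ satisfy $L(F)>0$. By convexity, the limit
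$$\lim_{t\to\infty}\ell^-(x+tF)/t$$
exists and does not depend on the base point $x$ in the open cone. It is finite: $\ell^-$ is at most a constant times the total length of a fixed filling family of curves, and those lengths are $O(t)$ by (8) and Lemma 11. Comparing the base points $x$ and $x'$ shows that the limit is zero.

By convexity again, $\ell^-(x+F)\le\ell^-(x)$. By continuity, this also holds for $F\in U\cap\ker L$. Then $\ell^++\ell^-$ is bounded on the affine space $x+(U\cap\ker L)$, which has positive dimension and constant boundary lengths. This contradicts properness. ∎

Theorem 3 is the case $\kappa=1$, since a Fuchsian representation with algebraic traces is conjugate to one with real algebraic entries.

*Proof of Theorem 1.* Necessity is Margulis's lemma. For sufficiency, conjugating by $-\mathrm{Id}$ if needed, we may assume $\alpha>0$. The linear part of $\Gamma$ is faithful.

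Suppose that the linear part is nonelementary. It has no elliptic elements, so it is discrete [Be, Thm. 8.3.1]. It is not cocompact, because cocompact groups admit no positive cocycle [GM]. It is therefore the holonomy of a surface $\Sigma$ as in Section 2.

Under $\mathbb R^{2,1}\cong\mathfrak{sl}_2(\mathbb R)$, the translation part $u$ defines an algebraic deformation $J=(1+\varepsilon u)j$ with $\kappa=0$. The function $\alpha_J$ is a positive multiple of $\alpha$ [GM]. Theorem 13 gives (1), and the action is proper by [GLM].

If the linear part is elementary, all its elements share an axis, since otherwise a commutator would be parabolic. So $\Gamma\cong\mathbb Z^r$. Fix a unit vector $x^0$ dual to the axis. The signed translation length and $\langle u,x^0\rangle$ are homomorphisms with the same sign on every element, so they are proportional. The first takes values in logarithms of algebraic numbers, and the second takes algebraic values. The Gelfond–Schneider theorem forces $r\le1$, and the action is proper. ∎

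*Proof of Corollary 2.* We may assume that $\Gamma\ne1$. Run two searches in parallel.

The first looks for nontrivial $\gamma,\gamma'$ with $\alpha(\gamma)\alpha(\gamma')\le0$. This is an exact computation with real algebraic numbers. By Theorem 1, it succeeds exactly when the action is not proper.

The second enumerates finite generating tuples of $\Gamma$, together with words expressing the given generators in them. It stops if the tuple consists of one element with $\alpha\ne0$, or if the tuple pairs the sides of a region bounded by disjoint crooked planes in Schottky position. For a given tuple, the latter is a first-order condition over the real algebraic numbers, so it is decidable by Tarski's theorem.

If the second search stops, the action is proper by Drumm's theorem [Dr]. Conversely, a proper noncyclic group of our kind has convex cocompact linear part, and so has such a fundamental domain by [DGK2, Thm. 1.7]. Hence exactly one of the searches stops. ∎
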